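# Optimal growth of Sobolev norms for periodic wave maps via folded Goursat problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal rate of growth of high Sobolev norms for the wave maps (WM) equation on the circle. For maps into a sphere, or into any closed manifold of constant nonzero curvature, every smooth solution grows in $H^s\times H^{s-1}$ at most like $t^{\rho(s)}$, where $\rho(s)=\max\{(s-1)/2,\ s-3/2\}$. We construct arbitrarily small smooth solutions which attain this rate up to logarithms, simultaneously for all $s>1$ and at all large times. For $s=2$ no logarithm is lost. The construction has two ingredients. A parallel frame converts the WM equation into the sine-Gordon equation, and a folding of one characteristic variable places any solution emanating from the unstable equilibrium inside a periodic wave map. For $s\ge2$ integrability is not needed, and the same exponent is optimal for every closed surface of nowhere vanishing curvature.

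## 1 Introduction

The wave maps (WM) equation is the basic model for a wave constrained to a curved space. It arises in field theory as the nonlinear sigma model, and in magnetism as the long-wave description of antiferromagnetic spin chains [11]. With periodic boundary conditions in one dimension it governs a map $\phi(t):\mathbb T=\mathbb R/2\pi\mathbb Z\to N$ through

$$\nabla_t\phi_t=\nabla_x\phi_x,\qquad(\phi,\phi_t)|_{t=0}=(\phi_0,\phi_1). \tag{1.1}$$

Here $N\subset\mathbb R^D$ is a closed connected Riemannian manifold and $\nabla$ is its covariant derivative. For the sphere the equation reads $\phi_{tt}-\phi_{xx}=(|\phi_x|^2-|\phi_t|^2)\phi$. Smooth solutions exist for all time by the work of Gu [9] and Ginibre & Velo [8]; see Keel & Tao [15] for rough data. Conservation of energy bounds

$$\|\phi[t]\|_s:=\|\phi(t)\|_{H^s}+\|\phi_t(t)\|_{H^{s-1}}$$

for $s=1$. We ask how fast these norms can grow for $s>1$, which measures how fast energy can move to small scales.

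For Hamiltonian PDEs on compact domains this question was raised by Bourgain [2]. He had earlier obtained polynomial upper bounds, as well as growing solutions of a wave equation with a specially designed dispersion law [1]. For the cubic Schrödinger equation, arbitrarily large finite growth on $\mathbb T^2$ was found by Colliander et al. [6] and quantified by Guardia & Kaloshin [10]. Unbounded orbits were constructed on $\mathbb R\times\mathbb T^d$ by Hani et al. [12], and for the cubic Szegő equation by Gérard & Grellier [7]. Very recently Chen obtained infinite cascades for the half-wave equation on $\mathbb T$ [3] and the Schrödinger equation on $\mathbb T^2$ [4]; see [5] for growth rates in the latter setting.

For (1.1), the pointwise conservation laws of Pohlmeyer [19] give the bound $O(t^{s-1})$ for every target (cf. Appendix A). For spheres the equation is completely integrable [19, 20], which might suggest that there is no growth at all. We know of no lower bound on the rate in the literature.

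We settle the question of the optimal exponent for all targets of constant nonzero curvature. Let

$$\rho(s):=\begin{cases}(s-1)/2,&1\le s\le2,\\ s-3/2,&s\ge2.\end{cases}$$

We prove in Theorem 3.1 that every smooth solution satisfies

$$\|\phi[t]\|_s\le C_{s,\phi}(1+|t|)^{\rho(s)}. \tag{1.2}$$

Conversely, Corollary 5.5 provides smooth solutions, with data arbitrarily $C^\infty$-close to a constant map at rest, such that for every $s>1$ and all large $t$

$$\|\phi[t]\|_s\ge c_s\begin{cases}t^{(s-1)/2}(\log t)^{-2},&1<s<2,\\ t^{1/2},&s=2,\\ t^{s-3/2}(\log t)^{6-4s},&s>2.\end{cases} \tag{1.3}$$

In particular $\log\|\phi[t]\|_s/\log t\to\rho(s)$ for all $s>1$. The bound (1.2) also holds for every closed surface. Its exponent remains optimal for $s\ge2$ whenever the Gauss curvature stays away from zero along some complete geodesic, for example on any ellipsoid or torus of revolution.

Our starting point is to express one derivative of the map in a parallel frame, as Hasimoto did for vortex filaments [13]. For the WM equation this gives Pohlmeyer's reduction to the sine-Gordon equation [19]. We combine it with a reparametrisation of one characteristic variable which is *not monotone*. The periodic wave map then runs through a piece of a non-periodic solution and retraces it, so that the piece has no effect on the rest of the circle.

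The resulting Goursat problem is known in optics as the long laser amplifier. The contraction of its leading pulse was described by Manakov [18], and rigorous asymptotics were obtained by Riemann–Hilbert methods by Kotlyarov & Minakov [16] and, in a different regime, by Li & Miller [17]. We do not use these asymptotics. Instead we prove directly the estimates we need for inputs that vanish to infinite order.

The two branches of $\rho$ come from two mechanisms. For $s\ge2$ the growth is due to a single front of width about $1/t$ (section 4). For $s<2$ it is due to trains of about $\sqrt t$ kinks, each of width about $1/\sqrt t$ (section 5).

## 2 The parallel frame and the folding construction

Throughout, $N$ is either a surface or has constant sectional curvature. In both cases its curvature tensor has the form

$$R(U,V)Z=K\big((V\cdot Z)U-(U\cdot Z)V\big) \tag{2.1}$$

for a smooth function $K$ on $N$. Constants $c,C>0$ may depend on $s$ and on the solution, but never on $t$.

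### 2.1 Properties of the WM equation

Let $u=t-x$ and $v=t+x$, and put $X=\phi_u=\frac12(\phi_t-\phi_x)$ and $Y=\phi_v=\frac12(\phi_t+\phi_x)$. Then (1.1) becomes

$$\nabla_vX=\nabla_uY=0, \tag{2.2}$$

and periodicity means $\phi(u+2\pi,v-2\pi)=\phi(u,v)$. We use two consequences of (2.2).

Firstly, $|X|$ depends only on $u$ and $|Y|$ only on $v$. Hence $X$ and $Y$ are bounded uniformly in time.

Secondly, if $\Phi(A,B)$ solves $\nabla_B\Phi_A=0$, then $\Phi(a(u),b(v))$ solves (2.2) for all smooth functions $a,b$, whether or not they are monotone.

### 2.2 Reduction to a Goursat problem

Let $\Sigma$ be the universal cover of $N$ if $N$ is a surface. Otherwise let $\Sigma$ be the complete simply connected surface of curvature $K$. There is a totally geodesic isometric immersion $\Sigma\to N$, and we regard wave maps into $\Sigma$ as wave maps into $N$. We orient $\Sigma$, and fix a unit speed geodesic $\gamma:\mathbb R\to\Sigma$ and a sign $\sigma=\pm1$.

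**Proposition 2.1.** *Let $\theta_0\in C^\infty(\mathbb R)$ vanish on $(-\infty,0]$. There are smooth functions $\Phi:\mathbb R^2\to\Sigma$ and $\theta:\mathbb R^2\to\mathbb R$ such that $\nabla_B\Phi_A=0$ and*

$$|\Phi_A|=|\Phi_B|=1,\qquad\Phi_A\cdot\Phi_B=-\sigma\cos\theta,\qquad|\nabla_A\Phi_A|=|\theta_A|.$$

*For $A\le0$ we have $\Phi=\gamma(B-\sigma A)$ and $\theta=0$, and everywhere*

$$\theta_{AB}=\sigma K(\Phi)\sin\theta,\qquad\theta(A,0)=\theta_0(A). \tag{2.3}$$

*Proof.* Let $\Phi(\cdot,0)$ be the unit speed curve with geodesic curvature $\theta_0'$ which equals $\gamma(-\sigma A)$ for $A\le0$. Let $\Phi(0,\cdot)=\gamma$.

These data extend uniquely to a smooth solution on $\mathbb R^2$, by the following classical argument. In a chart the equation reads $\Phi^k_{AB}=-\Gamma^k_{jl}(\Phi)\Phi^j_A\Phi^l_B$. For unit speed data on a horizontal and a vertical segment that meet, its integrated form is a contraction in $C^1$ on the rectangle they span. This only requires the sides to be shorter than a constant depending on $N$. Higher derivatives satisfy linear Volterra equations, so the solution is smooth. Its coordinate lines again have unit speed by section 2.1, so the step can be repeated with the same size until the plane is covered. By uniqueness, $\Phi=\gamma(B-\sigma A)$ for $A\le0$.

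Let $e_1=\Phi_B$ and let $e_2$ be its rotation by $\pi/2$. This frame is parallel in $A$. Define $\theta$ by

$$\Phi_A=-\sigma(\cos\theta\,e_1+\sin\theta\,e_2),\qquad\theta=0\ \text{ for }A\le0.$$

Then $\theta_A$ is the geodesic curvature of $\Phi(\cdot,B)$, so $\theta(\cdot,0)=\theta_0$. From $\nabla_B\Phi_A=0$ we get $\nabla_Be_1=-\theta_Be_2$. Since $\nabla_Ae_1=\nabla_Ae_2=0$, (2.1) gives

$$-\theta_{AB}\,e_2=\nabla_A\nabla_Be_1=R(\Phi_A,\Phi_B)e_1=-\sigma K\sin\theta\,e_2.\qquad\square$$

When $K$ is a nonzero constant we rescale the metric so that $|K|=1$ and take $\sigma=K$. Then (2.3) is the sine-Gordon equation $\theta_{AB}=\sin\theta$, for which $\theta=0$ is unstable.

### 2.3 Folding

**Construction A for a periodic wave map.** We are given $\varepsilon\in(0,1]$ and finitely many profiles $\theta_0^{(1)},\dots,\theta_0^{(M)}$ as in Proposition 2.1. We denote the corresponding solutions by $\Phi^{(r)},\theta^{(r)}$.

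1. Choose disjoint compact intervals $J_1,\dots,J_M\subset(0,2\pi)$, which we call *folds*. Choose $\alpha\in C^\infty(\mathbb R)$ with $\alpha(u+2\pi)=\alpha(u)-2\pi\sigma$. We require that $\alpha<0$ at all points of $[0,2\pi]$ outside the interiors of the folds. We also require that each $J_r$ contains an interval $I_r$ on which $\alpha$ increases affinely from $-1$ to $1$.
2. For $u\in[0,2\pi]$ and $v\in\mathbb R$ set
$$\phi(u,v)=\begin{cases}\Phi^{(r)}(\varepsilon\alpha(u),\varepsilon v),&u\in J_r,\\ \gamma(\varepsilon v-\sigma\varepsilon\alpha(u)),&\text{otherwise},\end{cases}$$
and extend by $\phi(u+2\pi,v-2\pi)=\phi(u,v)$.

**Proposition 2.2.** *The map $\phi$ is a smooth solution of (1.1). As $\varepsilon\to0$ its initial data tend to $(\gamma(0),0)$ in $C^\infty$.*

*Proof.* The two formulas agree near the endpoints of each fold, because $\alpha<0$ there. The second formula is invariant under $(u,v)\mapsto(u+2\pi,v-2\pi)$. Hence $\phi$ is smooth and periodic, and it solves (2.2) by section 2.1. At $t=0$ we have $v=-u$, so the functions $\Phi^{(r)}$ and $\gamma$ are evaluated at arguments that are $O(\varepsilon)$ in every $C^k$ norm. $\square$

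We now fix one fold and drop the index $r$. At time $t$ we have $v=2t-u$. The interval $I_r$ therefore corresponds to a segment $\{(A,b_t(A)):|A|\le\varepsilon\}$, where $b_t$ is affine and decreasing with

$$2\varepsilon t-2\pi\le b_t(A)\le2\varepsilon t. \tag{2.4}$$

We set $F_t(A):=\cos\theta(A,b_t(A))$ and write $\Delta_hf=f(\cdot+h)-f$ for $h>0$.

**Lemma 2.3.** *The following estimates hold.*

(i) *For $1<s\le2$, $\ \|\Delta_hF_t\|_{L^2(-\varepsilon,\varepsilon-h)}\le Ch^{s-1}\|\phi[t]\|_s$.*

(ii) *For $s>3/2$ and an integer $m>s$, $\ |\Delta_h^mF_t(A)|\le Ch^{s-3/2}\|\phi[t]\|_s$ whenever $-\varepsilon\le A\le\varepsilon-mh$.*

(iii) *$\|\theta_A(\cdot,2\varepsilon t)\|_{L^2(0,\varepsilon)}\le C(1+\|\phi[t]\|_2)$.*

*Proof.* Let $\mu=\varepsilon\alpha'|_{I_r}$ and $f=X\cdot Y$, viewed at time $t$ as a periodic function of $u$. On $I_r$ we have $f=-\sigma\mu\varepsilon F_t$, and $A$ is an affine function of $u$. Since $X,Y$ are uniformly bounded, the tame product estimate gives $\|f\|_{H^{s-1}}\le C\|\phi[t]\|_s$. Part (i) follows from Plancherel's theorem. Part (ii) follows from the Cauchy–Schwarz inequality:

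$$|\Delta_h^mf|\le\sum_{l\ne0}\min(2,|lh|)^m|\hat f_l|\le Ch^{s-3/2}\|f\|_{H^{s-1}}.$$

For (iii), note that $\nabla_xX=-\nabla_uX$ by (2.2). Hence $\mu^2|\theta_A(A,b_t(A))|=|\nabla_xX|\le|X_x|$ on $I_r$. As $\theta_{AB}$ is bounded, replacing $b_t(A)$ by $2\varepsilon t$ changes $\theta_A$ by $O(1)$. $\square$

## 3 The upper bound: A growth estimate for all smooth solutions

Let $X_m=\nabla_u^mX$ and $Y_m=\nabla_v^mY$. Integration along characteristics shows that each derivative costs at most one power of $t$. The point of this section is that, in $L^2$, the first derivative costs only half a power.

**Theorem 3.1 (Upper bound).** *Let $N$ be a closed surface or a closed manifold of constant curvature. Then every smooth solution of (1.1) satisfies (1.2) for all $s\ge1$.*

The passage to higher derivatives is contained in the following statement.

**Proposition 3.2.** *If a smooth solution satisfies $\|X_1(t)\|_{L^2}+\|Y_1(t)\|_{L^2}\le C(1+|t|)^{1/2}$, then $\|\phi[t]\|_{m+1}\le C_m(1+|t|)^{m-1/2}$ for every integer $m\ge1$.*

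*Proof.* See Appendix A. $\square$

*Proof of Theorem 3.1.* Let $q=|X|^2$, which is a smooth periodic function of $u$. By (2.1) and (2.2),

$$\nabla_vX_1=R(Y,X)X=K\big(qY-(X\cdot Y)X\big).$$

We have $X_1\cdot Y=\partial_u(X\cdot Y)$ and $2X\cdot X_1=q'$. Therefore

$$\partial_v|X_1|^2=K\big(2q\,\partial_u(X\cdot Y)-q'\,X\cdot Y\big)=\partial_uG+E,$$

where

$$G=2Kq\,X\cdot Y,\qquad E=-\big(3Kq'+2q\,dK(X)\big)X\cdot Y.$$

Both $G$ and $E$ are bounded uniformly in time. Integration over $\mathbb T$ gives

$$\frac{d}{dt}\int_{\mathbb T}(|X_1|^2-G)\,dx=2\int_{\mathbb T}E\,dx,$$

so $\|X_1\|_{L^2}^2\le C(1+|t|)$. The same holds for $Y_1$. Proposition 3.2 now gives (1.2) for integers $s\ge2$, and the case $s=1$ is conservation of energy. Since $\rho$ is affine between consecutive integers, the general case follows by interpolation. $\square$

**Remark 3.3.** Suppose $K$ is constant and $X$ has no zeros, and let $e=X/|X|$. The same computation gives the classical conservation law

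$$\partial_v\big(|\nabla_ue|^2/(2|X|)\big)=\partial_u(K\,Y\cdot e).$$

Thus $\|\phi[t]\|_2$ stays bounded if neither $X$ nor $Y$ vanishes anywhere. Growth requires zeros, such as those at the turning points of $\alpha$.

## 4 High regularity: Growth through a single contracting front

In this section one of the folds in Construction A carries the profile

$$\theta_0(A)=\exp(-\log^2A)\quad(A>0),\qquad\theta_0(A)=0\quad(A\le0). \tag{4.1}$$

This function is smooth, but it decays at $0$ only slightly faster than every power. On $[0,1]$ it satisfies $0\le\theta_0'\le2$.

### 4.1 Contraction of the front

The first result does not use integrability.

**Theorem 4.1.** *Assume that $\sigma K\ge\kappa>0$ along $\gamma$. Then for every $s>3/2$ and all large $t$,*

$$\|\phi[t]\|_s\ge c\,\big(t/\log^4t\big)^{s-3/2}.$$

*Proof.* Put $\ell=8\pi(\kappa\varepsilon t)^{-1}\log^4t$. We claim that, for large $t$, there is $A_*\in(0,\ell]$ with $\theta(A_*,b_t(A_*))=\pi/2$.

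Suppose not. Then $\theta(A,b_t(A))<\pi/2$ for $0\le A\le\ell$. For $a\le\ell$ let

$$\Omega_a=\{0\le A\le a,\ 0\le B\le b_t(A)\}.$$

As $b_t$ is decreasing, $\Omega_a$ contains the rectangle $[0,A]\times[0,B]$ whenever it contains $(A,B)$. The point $\Phi(A,B)$ lies within distance $\ell$ of $\gamma(B)$, so $\sigma K(\Phi)\ge\kappa/2$ on $\Omega_\ell$ for large $t$. By (2.3),

$$\theta(A,B)=\theta_0(A)+\int_0^B\!\!\int_0^AV\theta,\qquad V=\sigma K(\Phi)\frac{\sin\theta}{\theta}. \tag{4.2}$$

Let $a$ be the largest number in $[0,\ell]$ such that $|\theta|\le\pi$ on $\Omega_a$. There $V\ge0$, so the Neumann series of (4.2) shows that $\theta\ge0$. It follows that $\theta_B\ge0$, and hence $0\le\theta<\pi/2$ on $\Omega_a$. By continuity $a=\ell$, and so $V\ge\kappa/\pi$ on $\Omega_\ell$.

Now iterate (4.2) on $[\ell/2,\ell]\times[0,T]$, where $T=b_t(\ell)\ge\varepsilon t$. Using $(j!)^2\le(2j)!$ we find

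$$\theta(\ell,T)\ge\theta_0(\ell/2)\sum_{j\ge0}\frac{(\kappa\ell T/2\pi)^j}{(j!)^2}\ge e^{-\log^2t}\cosh(2\log^2t).$$

This exceeds $\pi/2$ for large $t$, a contradiction which proves the claim.

We have $F_t(A_*)=0$, while $F_t=1$ on $[-\varepsilon,0]$. The $m$-th difference of $F_t$ on the nodes $A_*,0,-A_*,\dots,-(m-1)A_*$ therefore has modulus $1$. Lemma 2.3(ii) gives $1\le C\ell^{s-3/2}\|\phi[t]\|_s$. $\square$

### 4.2 The exact rate for $s=2$

In constant curvature the logarithm can be removed at $s=2$ by means of the classical Bäcklund transformation.

**Theorem 4.2.** *If $\sigma K\equiv1$, then $\|\phi[t]\|_2\ge c\sqrt t$ for all large $t$.*

*Proof.* For $\lambda\ge4$ consider the system

$$\psi_A=\lambda\sin(\psi-\theta),\qquad(\psi-\theta)_B=\lambda^{-1}\sin\psi,\qquad\psi(1,0)=\theta_0(1).$$

Its compatibility condition is $\theta_{AB}=\sin\theta$, so it has a global smooth solution. This solution satisfies

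$$\lambda^2\partial_B\big(1-\cos(\psi-\theta)\big)+\partial_A(1+\cos\psi)=0. \tag{4.3}$$

We first estimate the two densities on the axes. On $B=0$ the function $\beta=\psi-\theta$ solves $\beta'=\lambda\sin\beta-\theta_0'$ with $\beta(1)=0$. Integrating backwards and using $0\le\theta_0'\le2$, we get $0\le\beta\le\arcsin(2/\lambda)$ on $[0,1]$. Hence $\lambda^2(1-\cos\beta)\le4$ there. Moreover $(e^{-\lambda A}\beta)'\le-e^{-\lambda A}\theta_0'$, so

$$\beta(0)\ge\int_0^1e^{-\lambda A}\theta_0'\,dA\ge e^{-1}\theta_0(1/\lambda)=e^{-1-\log^2\lambda}.$$

On $A=0$ we have $\psi_B=\lambda^{-1}\sin\psi$ with $\psi(0,0)=\beta(0)$. Thus

$$\int_0^\infty(1+\cos\psi(0,B))\,dB=\lambda\int_{\beta(0)}^\pi\cot\frac\psi2\,d\psi\le C\lambda\log^2\lambda.$$

Integrating (4.3) over $[0,A]\times[0,B]$ now gives, for all $A\in[0,1]$ and $B\ge0$,

$$\lambda^2\int_0^A\big(1-\cos(\psi-\theta)\big)(A',B)\,dA'+\int_0^B(1+\cos\psi)(A,B')\,dB'\le C\lambda\log^2\lambda,$$

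with $C$ independent of $\lambda$. Both integrands are nonnegative, and

$$1+\cos\theta\le2(1+\cos\psi)+2\big(1-\cos(\psi-\theta)\big).$$

For $B\ge16$ we choose $\lambda=\sqrt B$ and obtain

$$\int_0^1\!\!\int_0^B(1+\cos\theta)\,dB'dA\le C(\lambda+B/\lambda)\log^2\lambda\le C\sqrt B\log^2B. \tag{4.4}$$

Finally, $\partial_B(\theta_A^2/2)=\partial_A(1-\cos\theta)$. For every $A\in[0,\varepsilon]$ this implies

$$\frac12\int_0^\varepsilon\theta_A^2(A',B)\,dA'\ge\int_0^B\big(1-\cos\theta(A,B')\big)\,dB'=2B-\int_0^B\big(1+\cos\theta(A,B')\big)\,dB'.$$

Averaging over $A\in[0,\varepsilon]$ and using (4.4), we find $\int_0^\varepsilon\theta_A^2\,dA\ge4B-o(B)$. Lemma 2.3(iii) concludes the proof. $\square$

## 5 Low regularity: Growth through trains of kinks

For $s<2$ a single front does not saturate (1.2), and we need oscillations that fill a much larger region. In this section $\sigma K\equiv1$. We generate the oscillations from exponentially small tails of exact solutions of $\Theta_{yz}=\sin\Theta$.

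### 5.1 A train of well-separated kinks

#### The multi-kink formula

**Theorem 5.1 (Hirota [14]).** *Let $\lambda_1,\dots,\lambda_\nu>0$ be distinct and let $c_1,\dots,c_\nu\in\mathbb R$. Set*

$$\xi_j=\lambda_jy+z/\lambda_j+c_j,\qquad g_{lm}=2\log\Big|\frac{\lambda_l-\lambda_m}{\lambda_l+\lambda_m}\Big|<0,$$

$$\tau_\pm=\sum_{S\subset\{1,\dots,\nu\}}(\pm\mathrm i)^{|S|}\exp\Big(\sum_{m\in S}\xi_m+\sum_{l<m,\ l,m\in S}g_{lm}\Big).$$

*Then $\Theta=4\arg\tau_+$, with the continuous branch that tends to $0$ as $y\to-\infty$, is a smooth solution of $\Theta_{yz}=\sin\Theta$ on $\mathbb R^2$.*

Here $\tau_+$ has no real zeros. Indeed, by Cauchy's determinant formula $\tau_+=\det(I+\mathrm iH)$ for the real symmetric matrix $H_{lm}=2\sqrt{\lambda_l\lambda_m}\,(\lambda_l+\lambda_m)^{-1}e^{(\xi_l+\xi_m)/2}$.

#### Choice of parameters

For large $L$ let $d=\log^2L$ and $\nu=\lfloor L/d\rfloor$. For $1\le j\le\nu$ let

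$$\lambda_j=1+\frac j\nu,\qquad p_j(z)=L+jd-\frac z{\lambda_j^2},\qquad\eta_j=\lambda_j\big(y-p_j(z)\big),\qquad\xi_j=\eta_j-\sum_{l<j}g_{lj}.$$

We denote the resulting solution by $\Theta_L$. The numbers $p_j$ are the positions of the kinks. They start in $[L,2L]$ and satisfy $p_{j+1}-p_j\ge d$ for $z\ge0$. Moreover

$$-19L\le p_j(z)\le-L/2\qquad\text{for }10L\le z\le20L. \tag{5.1}$$

**Proposition 5.2.** *For all large $L$ the following hold, with constants $C,C_m$ independent of $L$.*

(a) *$|\partial_y^m\Theta_L(y,0)|\le C_me^{y-L}$ for $y\le1$ and $m\ge0$.*

(b) *If $z\ge0$ and $|y-p_j(z)|\le4$, then $|1-\cos\Theta_L-2\operatorname{sech}^2\eta_j|\le Ce^{-d/2}$.*

*Proof.* See Appendix B. $\square$

Thus the initial values of $\Theta_L$ are exponentially small on $y\le0$, yet they later produce $\nu$ kinks there. This behaviour survives a sufficiently accurate truncation.

**Lemma 5.3 (Stability).** *Let $\vartheta$ be a smooth solution of $\vartheta_{yz}=\sin\vartheta$ which vanishes for $y\le y_0$, for some $y_0\in\mathbb R$. Suppose that*

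$$|\vartheta(y,0)-\Theta_L(y,0)|\le e^{-100L+y/2}\qquad\text{for all }y\le0. \tag{5.2}$$

*Then $|\vartheta-\Theta_L|\le2e^{-20L}$ for $y\le0$ and $0\le z\le20L$.*

*Proof.* Let $W=\vartheta-\Theta_L$. By the explicit formula, $W=O(e^y)$ as $y\to-\infty$, locally uniformly in $z$. Hence the supremum $Q$ of $|W|e^{-y/2-4z}$ over the region is finite, and

$$|W(y,z)|\le|W(y,0)|+\int_0^z\!\!\int_{-\infty}^y|W|\le\big(e^{-100L}+Q/2\big)e^{y/2+4z}.$$

So $Q\le2e^{-100L}$, which gives the claim. $\square$

### 5.2 Superposition of trains

Each train is useful only during a bounded range of $\log t$. To cover all large times we use a sequence of trains. We distribute them over forty folds, so that trains in the same fold have very different sizes.

**Construction B for the profiles $\theta_0^{(1)},\dots,\theta_0^{(40)}$.** Fix a smooth $\chi:\mathbb R\to[0,1]$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Fix also a large integer $n_0$.

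1. For $n\ge n_0$ let $L_n=e^{n/4}$ and $k_n=300\,n(n+1)L_n$. With $y=k_n(A-1/n)$, define
$$f_n(A)=\chi(y)\big(1-\chi(y+300L_n)\big)\Theta_{L_n}(y,0).$$
This function vanishes for $A\le1/(n+1)$.
2. Let $\theta_0^{(r)}$ be the sum of the $f_n$ over all $n\ge n_0$ with $n\equiv r\pmod{40}$.

By Proposition 5.2(a), $\|f_n\|_{C^m}\le C_mk_n^me^{-L_n}$, which is summable in $n$ for each $m$. The profiles are therefore smooth, and they vanish on $(-\infty,0]$.

**Theorem 5.4.** *If forty of the folds in Construction A carry these profiles, then for $1<s\le2$ and all large $t$,*

$$\|\phi[t]\|_s\ge c\,t^{(s-1)/2}(\log t)^{-2}.$$

*Proof.* Let $T_n=k_nL_n=300\,n(n+1)e^{n/2}$. Since $T_{n+1}/T_n\to e^{1/2}<19/11$, for every large $t$ there is $n$ with

$$11T_n\le2\varepsilon t\le19T_n.$$

Then $n\asymp\log t$ and $k_n\ge c\sqrt t$. We write $L=L_n$ and $k=k_n$, and work in the fold with $r\equiv n\pmod{40}$. The function

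$$\vartheta(y,z)=\theta^{(r)}(1/n+y/k,\ kz)$$

solves $\vartheta_{yz}=\sin\vartheta$ and vanishes for $y\le-k/n$.

We verify (5.2) by considering the terms $f_m$ of the profile on $y\le0$.

- The terms with $m<n$ vanish there.
- The term $f_n$ differs from $\Theta_L(\cdot,0)$ only for $y\le-299L$. By Proposition 5.2(a) the difference is at most $Ce^{-150L+y/2}$.
- Let $m=n+40j$ with $j\ge1$. Then $|f_m|\le Ce^{-L_m}$, where $L_m=e^{10j}L$. On the support of $f_m$ we have
$$y\ge-k\Big(\frac1n-\frac1{m+1}\Big)\ge-300(40j+1)L.$$
Since $e^{10j}-150(40j+1)\ge1000j$, it follows that $|f_m|\le Ce^{-1000jL+y/2}$.

Summing these bounds proves (5.2) for large $n$.

We can now combine Lemma 5.3, Proposition 5.2(b) and (5.1). Recall that $1\le\lambda_j\le2$, and note that $2\operatorname{sech}^2(1/2)>3/2$ and $2\operatorname{sech}^2(2)<1/2$. For $10L\le z\le20L$ and every $j\le\nu$ we obtain

$$1-\cos\vartheta\ge\tfrac32\ \text{ if }|y-p_j(z)|\le\tfrac14,\qquad1-\cos\vartheta\le\tfrac12\ \text{ if }2\le y-p_j(z)\le4. \tag{5.3}$$

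All these points have $0<A\le1/n<\varepsilon$.

By (2.4), along the segment $B=b_t(A)$ the variable $z$ differs from $z_t=2\varepsilon t/k\in[11L,19L]$ by at most $2\pi/k\le1/8$. Also $|p_j'|\le1$. Hence (5.3) gives

$$|F_t(A+3/k)-F_t(A)|\ge1\qquad\text{whenever }|y-p_j(z_t)|\le1/8.$$

These values of $A$ form $\nu$ disjoint intervals of length $1/(4k)$. Since $d=n^2/16$, we have $\nu/k\ge cn^{-4}$. Lemma 2.3(i) with $h=3/k$ now yields

$$\|\phi[t]\|_s\ge ck^{s-1}(\nu/k)^{1/2}\ge c\,t^{(s-1)/2}(\log t)^{-2}.\qquad\square$$

### 5.3 The combined solution

The folds do not interact, so the two mechanisms can be placed in a single solution.

**Corollary 5.5 (Optimal growth).**

(a) *Let $N$ be closed, with constant nonzero sectional curvature. Every $C^\infty$-neighbourhood of a constant map at rest contains data whose solution satisfies (1.3) for every $s>1$ and all large $t$. For this solution*

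$$\lim_{t\to+\infty}\frac{\log\|\phi[t]\|_s}{\log t}=\rho(s)\qquad\text{for all }s>1, \tag{5.4}$$

*and no smooth solution has a larger growth exponent.*

(b) *Let $N$ be a closed surface containing a complete geodesic along which $\inf|K|>0$. There are smooth solutions, with data arbitrarily close to a constant map at rest, which satisfy (5.4) for all $s\ge2$. Again no smooth solution has a larger growth exponent.*

*Proof.* For (a), choose $\gamma$ with $\gamma(0)$ the given constant. Apply Construction A with $M=41$, using the forty profiles of Construction B and the profile (4.1). Theorems 4.1, 4.2 and 5.4 give (1.3) for every $\varepsilon\in(0,1]$, and Proposition 2.2 gives the smallness of the data.

For (b), let $\gamma$ be a lift of the given geodesic and let $\sigma$ be the sign of $K$ along it. Use a single fold with the profile (4.1), and apply Theorem 4.1 and Proposition 2.2.

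In both cases the matching upper bound is Theorem 3.1. $\square$

## 6 Concluding remarks

We have identified $\rho(s)$ as the exact growth exponent of smooth periodic wave maps into closed manifolds of constant nonzero curvature, for every $s>1$. It is attained along the whole time axis by arbitrarily small solutions. These solutions are exceptional: by Remark 3.3, growth in $H^2$ needs a zero of $\phi_t+\phi_x$ or $\phi_t-\phi_x$. Viewed as functions of one space variable, they also give global smooth wave maps on flat tori of any dimension which satisfy (1.3).

Three questions remain. We have not determined the optimal logarithmic corrections for $s\ne2$. For surfaces of variable curvature our bounds do not match when $1<s<2$, because the kink trains rely on an explicit formula. Finally, the proof of Theorem 3.1 uses (2.1), and we do not know whether a general target of dimension at least three allows faster growth.

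## Appendix A Proof of Proposition 3.2

We may assume $t\ge0$, and we write $\langle t\rangle=1+t$. By a *term of order $p$* we mean an expression $T(\phi)(Z_1,\dots,Z_q)$, where $T$ is a smooth $\mathbb R^D$-valued tensor field on $N$, each $Z_l$ is one of the $X_j$ or $Y_j$, and the indices $j$ add up to $p$.

Commuting derivatives and using (2.2), we have

$$\nabla_vX_m=\sum_{j=0}^{m-1}\nabla_u^j\big(R(Y,X)X_{m-1-j}\big).$$

Since $\nabla_uY=0$, the Leibniz rule shows that this is a finite sum of terms of order at most $m-1$. The same holds for $\nabla_uY_m$.

The fields $X,Y$ are bounded. Integration along characteristics and induction on $m$ therefore give

$$\|X_m\|_{L^\infty}+\|Y_m\|_{L^\infty}\le C_m\langle t\rangle^m,\qquad m\ge0. \tag{A.1}$$

This step is valid for any closed target. We claim that also

$$\|X_m\|_{L^2}+\|Y_m\|_{L^2}\le C_m\langle t\rangle^{m-1/2},\qquad m\ge1. \tag{A.2}$$

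The case $m=1$ is the hypothesis. Suppose (A.2) holds up to the index $p\ge1$. Then every term of order at most $p$ is $O(\langle t\rangle^{p-1/2})$ in $L^2$. To see this, estimate one factor of positive index by (A.2) and the others by (A.1); terms of order zero are bounded. Now

$$\frac d{dt}\|X_{p+1}\|_{L^2}^2=4\int_{\mathbb T}X_{p+1}\cdot\nabla_vX_{p+1}\,dx\le C\langle t\rangle^{p-1/2}\|X_{p+1}\|_{L^2},$$

and similarly for $Y_{p+1}$. This proves (A.2) for $m=p+1$.

Finally, applying $\partial_u$ or $\partial_v$ to a term of order $p$ gives a finite sum of terms of order at most $p+1$. As $\phi_x=Y-X$ and $\phi_t=X+Y$, the functions $\partial_x^{m+1}\phi$ and $\partial_x^m\phi_t$ are finite sums of terms of order at most $m$. They are therefore $O(\langle t\rangle^{m-1/2})$ in $L^2$ for $m\ge1$. $\square$

## Appendix B Proof of Proposition 5.2

We take $L$ so large that $d\ge16$ and

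$$|g_{lm}|\le2\log(4\nu)\le d/8.$$

**Part (a).** Let $z=0$ and let $y$ be complex with $\operatorname{Re}y\le2$. Since $\lambda_j\ge1$ and $\operatorname{Re}y<L$,

$$\operatorname{Re}\xi_j\le\operatorname{Re}y-L-jd+jd/8.$$

Hence $\sum_j|e^{\xi_j}|\le e^{\operatorname{Re}y-L}$. As all $g_{lm}$ are negative,

$$|\tau_\pm-1|\le\prod_j\big(1+|e^{\xi_j}|\big)-1\le2e^{\operatorname{Re}y-L}.$$

So $\Theta_L(\cdot,0)=-2\mathrm i(\log\tau_+-\log\tau_-)$ extends holomorphically to $\operatorname{Re}y<2$, where it is $O(e^{\operatorname{Re}y-L})$. Cauchy's estimates give (a).

**Part (b).** By our choice of the $\xi_m$, the exponent attached to a set $S$ in $\tau_+$ is

$$E(S)=\sum_{m\in S}\eta_m+\sum_{l<m,\ l\notin S,\ m\in S}|g_{lm}|.$$

Let $S_0=\{1,\dots,j-1\}$. Then $E(S_0\cup\{j\})=E(S_0)+\eta_j$. For a general $S$ put

$$U=\{l<j:l\notin S\},\qquad V=\{m>j:m\in S\},\qquad w=\sum_{l\in U\cup V}|l-j|.$$

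The only sets with $w=0$ are $S_0$ and $S_0\cup\{j\}$.

We count the pairs $(l,m)$ in the second sum defining $E(S)$.

- At most $\sum_{l\in U}(j-l)$ of them have $m\le j$.
- At most $\sum_{m\in V}(m-j)$ of them have $l\ge j$.
- The others lie in $U\times V$, and $|U||V|\le\frac12(|U|^2+|V|^2)\le w$.

So there are at most $2w$ pairs, and they contribute at most $dw/4$.

Since $|y-p_j|\le4\le d/4$ and consecutive positions differ by at least $d$, we have

$$|\eta_j|\le8,\qquad\eta_l\ge\tfrac34(j-l)d\ \ (l<j),\qquad\eta_m\le-\tfrac34(m-j)d\ \ (m>j).$$

Altogether $E(S)-E(S_0)\le8-dw/2$. Each pair $(U,V)$ arises from two sets $S$, so

$$\sum_{S:\,w\ge1}e^{E(S)-E(S_0)}\le2e^8\Big(\prod_{l\ge1}\big(1+e^{-dl/2}\big)^2-1\Big)\le Ce^{-d/2}.$$

Consequently

$$\tau_+=\mathrm i^{\,j-1}e^{E(S_0)}\big(1+\mathrm ie^{\eta_j}+O(e^{-d/2})\big),$$

and $\Theta_L=4\arctan e^{\eta_j}+O(e^{-d/2})$ modulo $2\pi$. The identity $1-\cos(4\arctan e^\eta)=2\operatorname{sech}^2\eta$ completes the proof. $\square$
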